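\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{bb}{Black Box}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hub}{\mathrm{Hub}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\sch}{\mathbf{s}}

\title{Sketching Earth Mover's Distance on Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A basic task in the streaming model is to estimate the earth mover's distance between two multisets of points from a fixed metric space. For shortest-path metrics of graphs, small $(1\pm\eps)$-approximate sketches were known for trees and for graphs close to trees. For planar graphs the best known approximation ratio in subpolynomial space was superconstant. We give a $(1\pm\eps)$-approximate linear sketch for every edge-weighted graph that excludes a fixed minor. For fixed $\eps$, on $n$ vertices and with polynomial aspect ratio, its dimension is $2^{O(\log^{6/7}n\,(\log\log n)^{3/2})}=n^{o(1)}$. It yields a one-pass algorithm for streams with insertions and deletions. Subdivided cliques require $\Omega(n^{1/4})$ bits, so a minor-closed class admits subpolynomial space exactly when it is not the class of all graphs.
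\end{abstract}

\section{Introduction}

The earth mover's distance (EMD) between two multisets of equal size is the cost of a cheapest perfect matching between them. It is a standard way to compare distributions over a metric space, and its estimation has been studied since the introduction of dynamic geometric streams by Indyk~\cite{Ind04}.

In many settings the underlying space is a network, and mass must travel along its edges. McGregor and Stubbs~\cite{MS13} studied EMD sketches for such graph metrics. They obtained $(1\pm\eps)$-approximations whose size grows with the number of edges outside a spanning tree. That number is already linear for typical planar graphs. The general alternative is to embed the graph into a random tree, which gives an $O(\log n)$-approximation in polylogarithmic space~\cite{Cha02,FRT04,Ind06}. To our knowledge, no constant-factor approximation in $n^{o(1)}$ space was known for planar graphs, or even for graphs of bounded treewidth.

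In this paper we obtain a $(1\pm\eps)$-approximation in $n^{o(1)}$ space for every proper minor-closed class of graphs. The sketch does not store enough to solve the transportation problem. It stores enough to evaluate a few iterations of a convex optimization method at a few random places, and we show that this determines the cost.

\subsection*{Motivating Problem}

Consider a fixed road network on which units of supply and demand appear and disappear. We want to know the cost of serving all demand without recording where the units are.

\begin{problem}\label{prob:graph}
Let $G$ be a fixed connected graph on $n$ vertices with positive edge lengths. A stream of at most $U$ updates $x_p\leftarrow x_p\pm1$ defines a vector $x\in\mathbb{Z}^{V(G)}$ whose entries finally sum to zero. In one pass, output a $(1\pm\eps)$-approximation of the least cost of moving the positive part of $x$ onto its negative part.
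\end{problem}

The graph is not part of the stream. Tables that depend only on $G$, $\eps$ and $U$ are read-only and are not charged, and space means the number of bits kept between updates. We do not bound running time, or the resources of the final decoding step.

\subsection*{Contributions and Techniques}

Let $\Phi$ be the aspect ratio of the metric and let $h=\lceil\log_2(n\Phi)\rceil$. We make two contributions.

\begin{enumerate}
\item We give a general reduction. Suppose that approximate shortest paths at each scale pass through a bounded number of hubs per point, and that the metric embeds with expected distortion $1+\eps$ into graphs of polylogarithmic treewidth. Then EMD has a $(1\pm\eps)$-approximate linear sketch of dimension $2^{O(h^{6/7}\log^{3/2}h)}$ (Theorem~\ref{thm:main}).

\item Both hypotheses hold for minor-free graphs, by results of~\cite{BP24,CLPP23}. This solves Problem~\ref{prob:graph} in $n^{o(1)}$ space on every proper minor-closed class when $\Phi$ and $U$ are polynomial (Table~\ref{tab}). A lower bound for subdivided cliques shows that the class must be proper (Section~\ref{sec:app}).
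\end{enumerate}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|l|}
\hline
Work & Metrics & Approximation & Memory\\\hline
\cite{Cha02,FRT04,Ind06} & all & $O(\log n)$ & $\mathrm{polylog}(n)$\\\hline
\cite{ADIW09} & planar grid & $O(1/\delta)$ & $n^{O(\delta)}$\\\hline
\cite{MS13} & graphs & $1\pm\eps$ & grows with $|E(G)|-n+1$\\\hline
This paper & minor-free graphs & $1\pm\eps$ & $2^{O(\log^{6/7}n\,(\log\log n)^{3/2})}$\\\hline
\end{tabular}
\caption{Approximation and space for fixed $\eps$ and polynomial $\Phi,U$.}\label{tab}
\end{table}

We start from a crude approximation. Cutting a separator tree into $D$ layers of small blocks approximates EMD within a factor of about $D$, using blocks of size $2^{O(h/D)}$. An iterative method can improve this estimate. However, evaluating $T$ iterations by nested sampling has a cost exponential in $T$, so we need $T$ to be much smaller than $h$. We also cannot afford to recurse on all of a block.

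The first ingredient is a set of edge capacities that can be sketched, that admit a near-optimal flow, and that sum to about $Dh$ times the optimum. In the Euclidean geometry weighted by these capacities, a primal--dual method needs only about $D^{3/2}\sqrt h$ iterations. The second ingredient is that its preconditioner has low rank across every separator, so few samples suffice to apply it. The third is a linear sketch that supports all of the nested, data-dependent samples at once.

\subsection{Related Work}

EMD on a tree is isometric to a subspace of $\ell_1$, and Brody, Liang and Sun~\cite{BLS12} treated cycles. Embeddings into $\ell_1$ cannot handle planar graphs. Naor and Schechtman~\cite{NS07} proved a superconstant distortion bound for EMD on the grid, and Gartland and Ostrovskii~\cite{GO26} recently made it tight. Andoni, Krauthgamer and Razenshteyn~\cite{AKR15} ruled out sketches of constant size and constant approximation.

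The closest earlier work is that of Andoni, Do Ba, Indyk and Woodruff~\cite{ADIW09}, who approximate EMD on the grid by a sum of small EMD instances. Our block decomposition is an analogue of theirs for separator trees. It uses the Lipschitz extension by random retractions of~\cite{CKR05,LN05}.

Estimating a sum of subadditive functions of rows, by hashing the rows into buckets and refining a crude estimate, is a technique found in~\cite{ADIW09} and in the work of Braverman, Roytman and Vorsanger~\cite{BRV15}. Lemma~\ref{lem:sum} is a version of it based on precision sampling~\cite{AKO11}. Chen, Jayaram, Levi and Waingarten~\cite{CJLW22} used nested precision sampling for EMD in high dimension.

Sherman~\cite{She17} boosted crude transshipment approximators by first-order methods, and weighted electrical flows were used as a subroutine in~\cite{CKMST11}. Our iteration is a standard primal--dual method~\cite{CP11}, evaluated locally in the spirit of~\cite{NO08}. The proof of Theorem~\ref{thm:flow} is a discrete Lipschitz truncation argument~\cite{AF84}. Rounding with a random offset to make approximate values consistent is an idea of Saks and Zhou~\cite{SZ99}.

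\section{Problem Definition and Notation}

Let $(X,d)$ be an $n$-point metric space with nonzero distances in $[1,\Phi]$. A \emph{demand} is a real vector whose entries sum to zero. For a demand $y$ on a finite metric space $(V,\ell)$, Kantorovich duality gives its transportation cost as
\[
\|y\|_\ell=\max\{\ip{\varphi}{y}:\varphi:V\to\R\text{ is $1$-Lipschitz}\}.
\]
We write $\|x\|$ for $\|x\|_d$. The general form of our problem is the following.

\begin{problem}\label{prob:gen}
Find a random linear map of small dimension from whose value on any fixed demand $x\in\R^X$ one can compute a $(1\pm\eps)$-approximation of $\|x\|$ with probability $3/4$.
\end{problem}

\begin{theorem}\label{thm:main}
Consider a family of metric spaces for which Black Boxes~\ref{bb:hub} and~\ref{bb:host} below exist for every $\eta\in(0,1)$, with $k\le k(\eta)$ and $m\le h^{c(\eta)}$. For every fixed $\eps>0$, Problem~\ref{prob:gen} has a solution of dimension
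\[
2^{O(h^{6/7}\log^{3/2}h)}.
\]
On streams of at most $U\ge2$ unit updates, the same approximation is achieved in one pass with probability $2/3$, using $2^{O(h^{6/7}\log^{3/2}h)}\log U$ bits.
\end{theorem}

\begin{bb}[Hubs]\label{bb:hub}
For every $\rho>0$, sets $\Hub_\rho(p)\subseteq X$ of size at most $k$, one for each $p\in X$, such that:
\begin{enumerate}
\item[(a)] $d(p,z)\le3\rho$ for all $z\in\Hub_\rho(p)$;
\item[(b)] if $d(p,q)\le\rho$, then $p$ and $q$ have a common hub $z$ with $d(p,z)+d(z,q)\le d(p,q)+\eta\rho$;
\item[(c)] for every $p$, the points within distance $\rho$ of $p$ all have a common hub.
\end{enumerate}
\end{bb}

\begin{bb}[Embedding]\label{bb:host}
A random graph $H$ with positive edge lengths, treewidth less than $m$ and $X\subseteq V(H)$, such that $d_H(p,q)\ge d(p,q)$ and $\E\,d_H(p,q)\le(1+\eta)d(p,q)$ for all $p,q\in X$.
\end{bb}

We use the first black box with $\eta=\eps^2$ and the second with $\eta=\eps$. We assume that $\eps$ is below a small absolute constant and that $h$ is large. We prove an error bound of $O(\eps)$ with an absolute constant, and rescaling $\eps$ gives the theorem. All other hidden constants may depend on $\eps$, $k$ and $c$.

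\begin{definition}[Flow]
For an ordered pair $e=(p,q)$ of distinct points, the \textbf{slope} $\nabla_e\varphi$ is $\varphi(p)-\varphi(q)$ divided by the distance from $p$ to $q$. A \textbf{flow} for $x$ on a set of pairs is a vector $y$ with $\sum_ey_e\nabla_e\varphi=\ip{\varphi}{x}$ for all $\varphi$. Thus $y_e$ is signed mass times length, and the cost of $y$ is $\|y\|_1$.
\end{definition}

We turn the graph $H$ into a tree of separators. Discard the components that miss $X$, and remove a fixed point $o\in X$. Any subgraph of $H$ has a separator of at most $m$ vertices that splits it into two sides, each containing at most $2/3$ of its points of $X$. Assign the separator to a tree node and recurse on both sides. When a side contains at most one point of $X$, keep only that point. The resulting binary tree has height $O(h)$.

Let $D=\kappa=\lceil h^{1/7}\rceil$, and let $K=\Theta(h^{6/7})$ be a sufficiently large multiple of $\kappa$. Pad the tree with empty nodes so that it is complete and has $DK$ levels.

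\begin{definition}[Host]
Let $V_v$ be the set assigned to node $v$. The \textbf{host} is $V=\{o\}\cup\bigcup_vV_v$ with the metric $\ell=d_H$. Let $V^v$ be the union of the sets $V_u$ in the subtree of $v$. Let $\partial v$ consist of $o$ and the sets of the strict ancestors of $v$. The \textbf{edges} are the pairs $\{p,q\}$ with $p\in V_v$ and $q\in V_v\cup\partial v$ for some $v$, each with a fixed orientation. We write $E$ for the set of edges and $E^v$ for those with an endpoint in $V^v$.
\end{definition}

By construction, the host has the following property:
\begin{equation}\label{eq:geo}
\parbox{0.85\textwidth}{if $\{p,q\}$ is not an edge, then $\ell(p,q)=\ell(p,z)+\ell(z,q)$ for some $z$ that is $o$ or belongs to a common ancestor of the nodes of $p$ and $q$.}
\end{equation}
Hence any two points are joined by a shortest path with at most two edges. We set
\[
\mu=mDK+1,\qquad B=\mu+m2^K,\qquad L=DK/\kappa .
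\]
Note that $|V_v\cup\partial v|\le\mu=h^{O(1)}$ and $B=2^{O(K)}$.

\begin{definition}[Term]
A \textbf{term} is a function $x\mapsto F(z(x))$, where $z$ is a linear map into $\R^B$ and $F:\R^B\to[0,\infty)$ is $1$-Lipschitz for the $\ell_1$ norm, with $F(0)=0$. Its \textbf{mass} is $\|z(x)\|_1$. Multiplying a term by $t>0$ gives the term with map $tz$ and function $tF(\cdot/t)$.
\end{definition}

We use three known facts.
\begin{itemize}
\item \emph{Random retractions}~\cite{CKR05}. Let $Y$ be a nonempty set of at most $\mu$ points in a finite metric space $(V,\ell)$. There is a random map $r:V\to Y$ that fixes $Y$ and satisfies $\E\,\ell(r(p),r(q))\le\alpha\,\ell(p,q)$ for all $p,q$. Here $1\le\alpha=O(\log\mu)=O(\log h)$.
\item \emph{Auerbach's lemma.} A seminorm $|\cdot|$ on a space of dimension at most $B$ has linear coordinates $z$ on the quotient by its kernel, with $\|z(y)\|_\infty\le|y|\le\|z(y)\|_1$. So if $y$ depends linearly on $x$, then $|y|$ is a term of mass at most $B|y|$.
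\item \emph{Sketches for $\ell_1$}~\cite{Ind06,KNW10}. A linear sketch of constant dimension approximates the $\ell_1$ norm within a factor $2$ with probability $0.99$. For integer vectors it can be stored with logarithmic precision.
\end{itemize}

\section{Flows with Small Capacities}

In this section we find capacities that are sums of terms, have a small total, and admit a near-optimal flow. The first step takes place in $X$ and uses only the hubs.

Let $\rho_j=8^{j-1}$, and let $J=O(h)$ be the least index with $\rho_J\ge\Phi$. For $0\le j<J$, the \emph{clusters} of level $j$ are the nonempty sets $\{p:z\in\Hub_{\rho_j}(p)\}$, indexed by $z$. The only cluster of level $J$ is $X$. Clusters of level $j$ have diameter at most $6\rho_j$, and each point lies in at most $k$ of them. Each $p$ has a cluster $C_j(p)$ of level $j$ that contains all points within distance $\rho_j$ of $p$.

Choose a point $a_C$ in every cluster $C$. If $C$ has level $j<J$, its \emph{links} are the pairs from $a_C$ to
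\begin{itemize}
\item $a_{C'}$, for each cluster $C'$ of level $j+1$ that contains $a_C$, and
\item each point of $\Hub_{20\rho_j/\eps}(a_C)$.
\end{itemize}
Pairs with equal ends are omitted, so a cluster has at most $2k$ links. Define
\[
\|x\|_C=\max\{\ip{\psi}{x}:\psi:X\to\R\text{ is $1$-Lipschitz and vanishes outside }C\}.
\]

\begin{theorem}\label{thm:flow}
Let $M=8000/\eps$. Every demand $x$ has a flow $y$ on the links such that $\|y\|_1\le(1+32\eps)\|x\|$ and $|y_e|\le M\|x\|_C$ for every link $e$ of every cluster $C$.
\end{theorem}

\begin{proof}
By linear programming duality, the least cost of a flow within these bounds is
\[
\sup_\varphi\Big(\ip{\varphi}{x}-M\sum_C\sum_{e\text{ link of }C}\|x\|_C\,(|\nabla_e\varphi|-1)_+\Big).
\]
Fix $\varphi$, and let $\Delta_C$ be its largest absolute slope on a link of $C$, or $0$ if there is none. It suffices to show that
\begin{equation}\label{eq:dual}
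\ip{\varphi}{x}\le(1+32\eps)\|x\|+M\sum_C\|x\|_C\,(\Delta_C-1)_+ .
\end{equation}

\emph{Truncation at slope $\lambda$.} Write $p_j=a_{C_j(p)}$. Then $p_0=p$ and $d(p,p_j)\le6\rho_j$. Hence $p_j\in C_{j+1}(p)$, and unless its ends coincide, $(p_j,p_{j+1})$ is a link of $C_j(p)$ of length at most $6\rho_{j+1}$. The chain from $p_0$ to $p_j$ has length at most $7\rho_j$.

Call $C$ \emph{bad} if $\Delta_C>\lambda$. Let $i(p)$ be one more than the largest $j$ for which $C_j(p)$ is bad, or $0$ if there is no such $j$. Put $f_\lambda(p)=\varphi(p_{i(p)})$. Put $s_\lambda(p)=\rho_{i(p)}$ if $i(p)>0$, and $s_\lambda(p)=0$ otherwise. We claim that
\begin{equation}\label{eq:almost}
|f_\lambda(p)-f_\lambda(q)|\le\lambda\big((1+30\eps)d(p,q)+30s_\lambda(p)+30s_\lambda(q)\big).
\end{equation}
Let $p\ne q$. Let $j_0$ be the largest index at most $J$ with $\rho_{j_0}\le\eps\,d(p,q)$, or $0$ if there is none. Let $j=\max(j_0,i(p),i(q))$. If $j=J$, then $p_j=q_j$. Otherwise $d(p,q)<8\rho_j/\eps$, so $d(p_j,q_j)\le20\rho_j/\eps$. In that case links join $p_j$ and $q_j$ through a common hub, with a detour of at most $20\eps\rho_j$.

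Adding the two chains gives a walk from $p_{i(p)}$ to $q_{i(q)}$ on links of clusters that are not bad. If $j=0$, its length is at most $d(p,q)+3\eps\le(1+3\eps)d(p,q)$. If $j\ge1$, its length is at most $d(p,q)+30\rho_j$, and $\rho_j\le\eps\,d(p,q)+s_\lambda(p)+s_\lambda(q)$. This proves \eqref{eq:almost}.

Define
\[
\varphi_\lambda(p)=\min_q\big\{f_\lambda(q)+30\lambda s_\lambda(q)+(1+30\eps)\lambda\,d(p,q)\big\}.
\]
This function is $(1+30\eps)\lambda$-Lipschitz, and \eqref{eq:almost} gives $|\varphi_\lambda-f_\lambda|\le30\lambda s_\lambda$. In particular $\varphi_\lambda=\varphi$ for large $\lambda$.

\emph{Comparing two truncations.} Let $g=\varphi_{2\lambda}-\varphi_\lambda$, which is $6\lambda$-Lipschitz. We have $s_{2\lambda}\le s_\lambda$. The points that define $f_{2\lambda}(p)$ and $f_\lambda(p)$ are joined by a part of the chain of $p$ on which the slopes are at most $2\lambda$. So $|f_{2\lambda}-f_\lambda|\le14\lambda s_\lambda$, and therefore $|g|\le104\lambda s_\lambda$.

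For a cluster $C$ of level $j$, let $\theta_C(p)=\min(\rho_j,d(p,X\setminus C))$. List the clusters that are bad for $\lambda$ as $C^1,\dots,C^t$. Put $\Theta_0=0$ and $\Theta_i=1000\lambda\max_{l\le i}\theta_{C^l}$. If $s_\lambda(p)>0$, then $s_\lambda(p)=8\theta_C(p)$ for the bad cluster $C=C_{i(p)-1}(p)$. Hence $|g|\le\Theta_t$.

Let $g_i=\max(-\Theta_i,\min(g,\Theta_i))$, so that $g_0=0$ and $g_t=g$. The function $g_i-g_{i-1}$ is $2000\lambda$-Lipschitz and vanishes outside $C^i$. It follows that
\[
\ip{\varphi_{2\lambda}-\varphi_\lambda}{x}\le2000\lambda\sum_{C:\,\Delta_C>\lambda}\|x\|_C .
\]
Summing over $\lambda=(1+\eps)2^i$ for $i\ge0$ gives
\[
\ip{\varphi}{x}\le(1+30\eps)(1+\eps)\|x\|+4000\sum_{C:\,\Delta_C>1+\eps}\Delta_C\|x\|_C .
\]
Since $\Delta_C\le2(\Delta_C-1)/\eps$ in the last sum, \eqref{eq:dual} follows.
\end{proof}

We do not sketch $\|x\|_C$ directly, since a cluster may be large. We bound it by splitting $x$ into small pieces.

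\begin{definition}[Block]
A \textbf{block} is a node $\beta$ of a host whose depth is a multiple of $K$. The blocks form $D$ \textbf{layers}. Let $Z_\beta$ consist of $\partial\beta$ and the sets $V_u$ in the top $K$ levels of the subtree of $\beta$. Let $E_\beta$ be the set of edges inside $Z_\beta$.
\end{definition}

We have $|Z_\beta|\le B$. By \eqref{eq:geo}, the Lipschitz constant of a function on $Z_\beta$ is its largest absolute slope on $E_\beta$. The next lemma is proved in Appendix~\ref{app:blocks}.

\begin{lemma}\label{lem:blocks}
For every host there are linear maps $P_\beta:\R^{Z_\beta}\to\R^V$ that vanish on constants and satisfy the following.
\begin{enumerate}
\item[(a)] $\sum_\beta P_\beta(\varphi|_{Z_\beta})=\varphi-\varphi(o)$ for every $\varphi\in\R^V$.
\item[(b)] $\nabla_eP_\beta\chi=\sum_{e'\in E_\beta}a_\beta(e,e')\nabla_{e'}\chi$, where $\sum_{e'}|a_\beta(e,e')|\le2\alpha$, and $a_\beta(e,\cdot)=0$ for $e\notin E^\beta$.
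\item[(c)] Let $v$ be a strict descendant of $\beta$, and suppose $a_\beta(e,e')\ne0$. If $e\in E^v$, then both ends of $e'$ lie in $V^v\cup\partial v$. If $e\notin E^v$, then $e'\notin E^v$.
\item[(d)] The demands $x_\beta=P_\beta^{\top}x$ on $Z_\beta$ satisfy $x=\sum_\beta x_\beta$ and $\sum_\beta\|x_\beta\|_\ell\le2\alpha D\|x\|_\ell$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cap}
Draw independent hosts $(V',\ell')$ and $(V,\ell)$. There are capacities $w(e)$ on the edges of the second host, with total $W$, such that:
\begin{enumerate}
\item[(a)] each $w(e)$ is a sum of $2^{O(h)}$ terms, chosen independently of $x$, of total mass at most $Bw(e)$;
\item[(b)] $x$ has a flow $y^*$ on $E$ with $|y^*_e|\le w(e)$, and so $W\ge\|x\|_\ell\ge\|x\|$;
\item[(c)] for some fixed $\Lambda=O(\alpha Dh)$ we have $\E W\le\Lambda\|x\|/100$, and with probability $0.98$ both $W\le\Lambda\|x\|$ and $\|y^*\|_1\le(1+O(\eps))\|x\|$.
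\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu(p)$ be a point of $X$ nearest to $p\in V'$. For a demand $y$ on $V'$, let $|y|_C$ be the maximum of $\ip{\psi}{y}$ over $1$-Lipschitz functions on $V'$ that vanish outside $\nu^{-1}(C)$. A point of $V'$ lies in at most $k$ of these sets per level. So the sum of one such function for each cluster of a level is $2k$-Lipschitz, and
\begin{equation}\label{eq:overlap}
\sum_C|y|_C\le2k(J+1)\|y\|_{\ell'} .
\end{equation}

Next we show that $\|x\|_C\le4|x|_C$. Let $\psi$ be $1$-Lipschitz on $(X,d)$ and vanish outside $C$. The function $\psi^+(p)=\max_{q\in X}(\psi(q)-2\ell'(p,q))_+$ is a $2$-Lipschitz extension of the positive part of $\psi$. If $\psi^+(p)>0$, then $\psi(q)>2\ell'(p,q)\ge d(q,\nu(p))$ for some $q$, and so $\nu(p)\in C$. Extending the negative part in the same way proves the inequality.

Let $x'_\beta$ be the pieces of $x$ in the first host, and put $w_C=4M\sum_\beta|x'_\beta|_C$. Then $w_C\ge M\|x\|_C$. Route each link $f$ along a fixed shortest path of edges in the second host, and define
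\[
w(e)=\sum_C\ \sum_{\substack{f\text{ link of }C\\ f\text{ routed through }e}}\frac{\ell(e)}{d(f)}\,w_C .
\]
Auerbach's lemma gives (a). Rerouting the flow $y$ of Theorem~\ref{thm:flow} gives (b).

Rerouting multiplies the cost of each link by a factor that is at least $1$ and has mean at most $1+\eps$. Since $y$ does not depend on the hosts, Markov's inequality gives $\|y^*\|_1\le(1+100\eps)\|y\|_1$ with probability $0.99$. Finally, independence of the hosts, \eqref{eq:overlap} and Lemma~\ref{lem:blocks}(d) give
\[
\E W\le(1+\eps)\cdot2k\cdot4M\cdot2k(J+1)\cdot2\alpha D\cdot\E\|x\|_{\ell'}=O(\alpha Dh)\|x\| .
\]
A second use of Markov's inequality completes (c).
\end{proof}

\section{Algorithm for Estimating the Cost}

From now on we work in the second host. If $x=0$, the sketch is zero and we output $0$, so assume $x\ne0$. We first describe an algorithm that has access to certain rounded statistics of $x$. We then show that it reads few of them, and that a linear sketch recovers those exactly.

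\begin{definition}[Station]
A \textbf{station} is a node whose depth is a multiple of $\kappa$. The stations form a tree with $L$ levels and arity $2^\kappa$, and in this section children and depths refer to that tree. A station $v$ \textbf{owns} the edges of $E^v$ that lie in $E^c$ for no child $c$. There are at most $2^\kappa\mu^2$ of them.
\end{definition}

\begin{definition}[Record]
The \textbf{record} of a station $v$ lists $w(e)$ for each edge that $v$ owns, and $W(c)=\sum_{e\in E^c}w(e)$ for each child $c$. If $v$ is a block $\beta$, it also lists the Auerbach coordinates of $x_\beta$ for $\|\cdot\|_\ell$, and the numbers
\[
c_\beta(e')=2\alpha\sum_e|a_\beta(e,e')|\,w(e),\qquad e'\in E_\beta .
\]
\end{definition}

A record has at most $N=4B^3$ entries. Each entry is a sum of terms, except for the coordinates, each of which is the difference of two terms (its positive and negative parts). By Lemmas~\ref{lem:blocks} and~\ref{lem:cap}, the total mass $Z$ of all the terms in all records satisfies
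\begin{equation}\label{eq:mass}
W\le Z\le2^{O(K)}W .
\end{equation}

\subsection{Rounding the Records}

Suppose that we have a number $\omega_0\in[W,2W]$. Let $\gamma=1/(100\alpha^2B^2NL)$, and draw an independent uniform offset $\zeta_v\in(0,1)$ for each station. We define weights $\omega(v)\ge W(v)$ from the top down, starting with $\omega_0$ at the root. Given $\omega(v)$, round each entry $s$ of the record of $v$ to
\[
\hat s=\gamma\omega(v)\Big\lceil\frac{s}{\gamma\omega(v)}+\zeta_v\Big\rceil\in\big(s,\ s+2\gamma\omega(v)\big).
\]
The numbers $\hat W(c)$ sum to at most $(1+1/L)\omega(v)$ over the children $c$. Increase them by equal amounts until their sum is exactly this value, and call the results $\omega(c)$. Define
\[
\pi(c)=\frac{\omega(c)}{(1+1/L)\,\omega(v)}\in[\gamma/2,1].
\]
For $u$ in the subtree of $v$, let $\pi(u|v)$ be the product of $\pi$ along the path from $v$ to $u$, excluding $v$. On each level of the subtree, the numbers $\pi(u|v)$ sum to $1$ and the weights $\omega(u)$ sum to at most $3\omega(v)$. Consequently
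\begin{equation}\label{eq:weights}
\frac{\omega(u)}{3\omega(v)}\le\pi(u|v)\le\frac{\omega(u)}{\omega(v)},\qquad
\sum_{e\in E^v}\big(\hat w(e)-w(e)\big)\le6NL\gamma\,\omega(v)\le\frac{\omega(v)}{4\alpha^2B^2}.
\end{equation}
In particular, $\sum_{e\in E^v}\hat w(e)\le2\omega(v)$.

\subsection{The Iteration}

Let $\mathcal H=\R^E$, with inner product $\sum_e\hat w(e)\xi(e)\xi'(e)$. A vector $\xi$ represents the flow $\hat w(e)\xi(e)$, whose cost is $\mathcal F(\xi)=\sum_e\hat w(e)|\xi(e)|$. Put $\xi^*=y^*/\hat w$, so that $\|\xi^*\|_\infty\le1$.

For each block, give the functions on $Z_\beta$ modulo constants the Euclidean norm whose square is
\[
Q_\beta(\chi)=\sum_{e'\in E_\beta}\Big(\hat c_\beta(e')+\frac{\omega(\beta)}{B^2}\Big)(\nabla_{e'}\chi)^2 .
\]
Let $\mathcal K$ be the orthogonal sum of these spaces. Define $A_\beta\chi=(\nabla_eP_\beta\chi)_{e\in E}$, and let $A:\mathcal K\to\mathcal H$ be the sum of the maps $A_\beta$. Let $S=AA^*=\sum_\beta A_\beta A_\beta^*$. Let $b\in\mathcal K$ represent the functional $\chi\mapsto\sum_\beta\ip{\chi_\beta}{x_\beta}$. Define $\hat b$ in the same way from the demands $\hat x_\beta$ that have the rounded coordinates.

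Let $\Pi^v$ and $\Pi_v$ be the coordinate projections of $\mathcal H$ onto $E^v$ and onto the edges that $v$ owns. Then $S=\sum_vS_v$, where
\[
S_v=\Pi_vS\Pi^v+\sum_{c\text{ child of }v}\Pi^cS(\Pi^v-\Pi^c).
\]

To apply $S$ we sample. Let $T=\lceil\alpha D\sqrt\Lambda/\eps\rceil$, and let $R=2^\kappa h^{c'}$ for a large integer constant $c'$. For each $0\le t\le T$, $1\le i\le R$ and station $a$, draw an independent uniform coin $U_{t,i}(a)\in(0,1)$. Let $I_{t,i}(u|v)$ indicate that $U_{t,i}(a)\le\pi(a)$ for all stations $a\neq v$ on the path from $v$ to $u$. Its mean is $\pi(u|v)$. Define
\[
Y^v_t\,g=\frac1R\sum_{i=1}^R\ \sum_{u\text{ in the subtree of }v}\frac{I_{t,i}(u|v)}{\pi(u|v)}\,\Pi_ug,
\qquad\tilde S_t=\sum_vS_vY_t^v .
\]

\begin{algorithm}[h]
\caption{Estimate-Cost}\label{alg}
\begin{algorithmic}
\State $\sigma=\alpha\sqrt\Lambda$,\quad $\tau=1/(\sigma D)$,\quad $\xi^0=0$
\For{$t=0$ to $T-1$}
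\State $g^t=\xi^t+\sum_{s=1}^t\xi^s$
\State $\lambda^t=\sigma\big((t+1)A\hat b-\tilde S_tg^t\big)$
\State For each $e$, let $\xi^{t+1}(e)$ minimize $\tau|z|+\frac12\big(z-\xi^t(e)-\tau\lambda^t(e)\big)^2$ over $z\in[-1,1]$
\EndFor
\State $\bar g(e)=\frac1T\sum_{t=1}^T|\xi^t(e)|$ for each $e$
\State Return $\sum_e\hat w(e)\,(Y_T^{\mathrm{root}}\bar g)(e)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:alg}
Fix hosts for which the event in Lemma~\ref{lem:cap}(c) holds, and fix $\omega_0$ and the offsets. With probability $0.98$ over the coins, Algorithm~\ref{alg} returns $(1\pm O(\eps))\|x\|$.
\end{theorem}

The proof is in Appendix~\ref{app:alg}. It bounds the operator $A$, then the sampling error, and then the progress of the iteration.

\subsection{Running the Algorithm from a Sketch}

A \emph{schedule} $\sch$ assigns a pair $(t,i)$ to each depth $1,\dots,L-1$, and consists of at most $T+1$ runs of equal pairs. The set $\Sigma$ of schedules satisfies $|\Sigma|\le(L(T+1)R)^{T+1}$. A station $u$ is \emph{$\sch$-active} if $U_{\sch(\mathrm{depth}(a))}(a)\le\pi(a)$ for every non-root station $a$ on the path from the root to $u$. It is \emph{active} if it is $\sch$-active for some $\sch$. For each schedule, the expected number of $\sch$-active stations is $L$.

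\begin{lemma}\label{lem:local}
The output of Algorithm~\ref{alg} can be computed from the hosts, $\omega_0$, the coins and the rounded records of the active stations.
\end{lemma}

\begin{proof}
The \emph{rank} of an active station $u$ is the least number of runs, down to the depth of $u$, in a schedule that makes $u$ active. The root has rank $0$, and the rank of an ancestor of $u$ is at most that of $u$. If $v$ has rank $j\le T$ and $I_{t,i}(u'|v)=1$, then $u'$ is active and has rank at most $j+1$. The rounded record of $v$ determines $\omega$ and $\pi$ on its children, so all active stations can be found from the top down.

We show by induction on $t$ that $\xi^0,\dots,\xi^t$ can be computed on the edges owned by stations of rank at most $T+1-t$. This is clear for $t=0$. Let $e$ be owned by a station $u$ of rank at most $T-t$. The value $(A\hat b)(e)$ depends only on the rounded records of the blocks on the path to $u$. The value $(\tilde S_tg^t)(e)$ involves $g^t(e')$ only when $e'$ is owned by a station sampled from $u$ or from one of its ancestors. Such a station has rank at most $T+1-t$. The entry of $S$ for $(e,e')$ depends only on $\hat w(e')$ and on the forms $Q_\beta$ of the blocks on the path to $u$. So $\xi^{t+1}(e)$ can be computed.

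The last line of the algorithm uses only stations of rank at most $1$.
\end{proof}

To read the records we use the following lemma, which is proved in Appendix~\ref{app:sum}.

\begin{lemma}\label{lem:sum}
Given $n'$ terms and $\eta,\delta\in(0,1/2)$, there is a linear sketch of dimension polynomial in $B$, $1/\eta$ and $\log(n'/\delta)$ with the following property. Let $\bar Z$ be a fixed upper bound on the total mass, known to the decoder. For any fixed subset of the terms, the decoder finds their sum within $\eta\bar Z$ with probability $1-\delta$.
\end{lemma}

\begin{theorem}\label{thm:read}
There is a linear sketch of dimension $(2^Kh^L|\Sigma|)^{O(1)}$ from which, with probability $0.95$, one obtains a value $\omega_0\in[W,2W]$ and the exact rounded records of all active stations. The value $\omega_0$ is independent of the coins and the offsets.
\end{theorem}

\begin{proof}
An $\ell_1$ sketch of the vectors $z(x)$ of all terms gives $\bar Z\in[Z,2Z]$. By \eqref{eq:mass}, Lemma~\ref{lem:sum} with $\eta=2^{-O(K)}$ then gives $\omega_0$. These two steps fail with probability at most $0.02$. When they succeed, $\bar Z\le2^{O(K)}\omega_0$.

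For a schedule $\sch$ and a station $u$, let
\[
\Gamma_\sch(u)=\prod_a\Big\lceil\min\Big(\frac{1}{U_{\sch(\mathrm{depth}(a))}(a)},\ \frac2\gamma\Big)\Big\rceil,
\]
where $a$ ranges over the non-root stations on the path to $u$. This number does not depend on $x$. Its factors are independent, so its mean is at most $(2+\ln(2/\gamma))^L=h^{O(L)}$. If $u$ is $\sch$-active, then the factor of $a$ is at least $1/\pi(a)$, and \eqref{eq:weights} gives
\begin{equation}\label{eq:heavy}
\Gamma_\sch(u)\ge\omega_0/\omega(u).
\end{equation}

For each $\sch$, multiply the terms in the record of every station $u$ by $\Gamma_\sch(u)$, and apply Lemma~\ref{lem:sum} to the resulting list with fresh randomness. By Markov's inequality, with probability $0.99$ all of these lists have mass at most $\Theta\bar Z$, where $\Theta=|\Sigma|h^{O(L)}$. Take $\delta=2^{-O(h)}/|\Sigma|$ so that, with probability $0.99$, the estimates succeed for every entry and every schedule. Then we know each entry of the record of $u$ within $2\eta\Theta\bar Z/\Gamma_\sch(u)$.

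Let $\eta_0=1/(200|\Sigma|LN)$. By \eqref{eq:heavy}, a choice of $\eta=(2^Kh^L|\Sigma|)^{-O(1)}$ makes this error at most $\eta_0\gamma\omega(u)$ whenever $u$ is $\sch$-active.

Given $\omega(u)$, rounding such an estimate of an entry $s$ yields $\hat s$, unless $s/(\gamma\omega(u))+\zeta_u$ lies within $\eta_0$ of an integer. Both $\omega(u)$ and the event that $u$ is $\sch$-active are independent of $\zeta_u$. So the probability that this happens for any entry of any active station is at most $|\Sigma|\cdot L\cdot N\cdot2\eta_0=0.01$. Outside these events, induction from the root recovers every active station and its rounded record exactly.
\end{proof}

\subsection{Space Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:cap} and~\ref{lem:local} and Theorems~\ref{thm:alg} and~\ref{thm:read}, the sketch gives $(1\pm O(\eps))\|x\|$ with probability at least $0.9$. The parameters satisfy
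\[
K,L=O(h^{6/7}),\qquad T=O\big(\alpha^{3/2}D^{3/2}h^{1/2}\big)=O(h^{5/7}\log^{3/2}h),\qquad\log R=O(h^{1/7}).
\]
Hence $\log|\Sigma|=O(T\log R)=O(h^{6/7}\log^{3/2}h)$. This also bounds $K+L\log h$, so the dimension is as claimed. Appendix~\ref{app:sum} converts the sketch into a streaming algorithm.
\end{proof}

\section{Applications}\label{sec:app}

We now return to Problem~\ref{prob:graph}.

\subsection*{Space Bounds for Minor-Free Graphs}

Let $G$ be an edge-weighted graph that excludes $K_r$ as a minor, where $r$ is fixed. The two black boxes come from the following results.

\begin{itemize}
\item Black Box~\ref{bb:host} is the main theorem of Cohen-Addad, Le, Pilipczuk and Pilipczuk~\cite{CLPP23}. It gives a non-contracting random embedding of $G$, with expected distortion $1+\eta$, into graphs of treewidth polynomial in $1/\eta$, $\log n$ and $\log\Phi$.

\item Black Box~\ref{bb:hub} follows from a theorem of Bourneuf and Pilipczuk~\cite{BP24}. Given a totally ordered partition of $V(G)$, a part $Y$ is \emph{weakly $s$-reachable} from a part $Y'$ if some path of length at most $s$ joins them and meets no part smaller than $Y$. They prove that for every $s_0>0$ there is an ordered partition into parts of diameter at most $s_0$ such that, for each $s>s_0$, at most $(rs/s_0)^{O(r)}$ parts are weakly $s$-reachable from any one part.
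\end{itemize}

To obtain hubs, take $s_0=\eta\rho/2$ and $s=2\rho$, and choose a representative in each part. Let $\Hub_\rho(p)$ consist of the representatives of the parts that are weakly $2\rho$-reachable from the part of $p$. Property (a) is immediate. For (b), use the smallest part that meets a shortest path from $p$ to $q$. For (c), use the smallest part that meets the ball of radius $\rho$ around $p$; any two vertices of this ball are joined inside it, through $p$, by a walk of length at most $2\rho$. Theorem~\ref{thm:main} now gives our main application.

\begin{corollary}\label{cor:minor}
Fix $r$ and $\eps>0$. On every connected $K_r$-minor-free graph with positive edge lengths, EMD has a $(1\pm\eps)$-approximate linear sketch of dimension $2^{O(h^{6/7}\log^{3/2}h)}$. If $\Phi,U\le n^{O(1)}$, then Problem~\ref{prob:graph} can be solved with probability $2/3$ using
\[
2^{O(\log^{6/7}n\,(\log\log n)^{3/2})}
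\]
bits. In particular this holds for planar graphs, graphs of bounded genus and graphs of bounded treewidth.
\end{corollary}

\subsection*{A Lower Bound Without an Excluded Minor}

\begin{theorem}\label{thm:lower}
For $\eps<1/3$ and $U\ge n$, Problem~\ref{prob:graph} requires $\Omega(n^{1/4})$ bits on the unweighted $n$-vertex graph obtained from $K_{2t}$ by subdividing every edge once, where $t$ is a multiple of $4$.
\end{theorem}

\begin{proof}
In Boolean Hidden Matching, Alice has $u\in\{0,1\}^t$. Bob has a perfect matching of $[t]$, with a bit $v_{ij}$ on each of its edges. Either $u_i\oplus u_j=v_{ij}$ for all of these edges, or for none. Deciding which case holds takes $\Omega(\sqrt t)$ bits of one-way communication~\cite{GKKRW08,VY11}.

Label the vertices of $K_{2t}$ by $[t]\times\{0,1\}$. Alice places a unit of supply at each $(i,u_i)$. For each matching edge $ij$, Bob places a unit of demand at the midpoint of $\{(i,0),(j,1\oplus v_{ij})\}$ and another at the midpoint of $\{(i,1),(j,v_{ij})\}$.

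In the first case, the demands are adjacent to distinct supplies and the cost is $t$. In the second case, one demand of each pair has no adjacent supply, so it is at distance at least $3$ from every supply. The cost is then at least $2t$. A $(1\pm\eps)$-approximation separates the two cases, and $n=\Theta(t^2)$.
\end{proof}

\begin{corollary}
Fix $0<\eps<1/3$, and let $\Phi$ and $U$ range over polynomial values. Problem~\ref{prob:graph} can be solved in $n^{o(1)}$ bits on a minor-closed class of graphs if and only if the class does not contain all graphs.
\end{corollary}

\begin{proof}
A proper minor-closed class excludes some $K_r$, so Corollary~\ref{cor:minor} applies. The class of all graphs contains those of Theorem~\ref{thm:lower}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AF84} E. Acerbi and N. Fusco. Semicontinuity problems in the calculus of variations. \emph{Arch. Rational Mech. Anal.}, 86, 1984.

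\bibitem{ADIW09} A. Andoni, K. Do Ba, P. Indyk, and D. Woodruff. Efficient sketches for earth-mover distance, with applications. In \emph{FOCS}, 2009.

\bibitem{AKO11} A. Andoni, R. Krauthgamer, and K. Onak. Streaming algorithms via precision sampling. In \emph{FOCS}, 2011.

\bibitem{AKR15} A. Andoni, R. Krauthgamer, and I. Razenshteyn. Sketching and embedding are equivalent for norms. In \emph{STOC}, 2015.

\bibitem{BP24} R. Bourneuf and M. Pilipczuk. Bounding $\varepsilon$-scatter dimension via metric sparsity. arXiv:2410.10191, 2024.

\bibitem{BRV15} V. Braverman, A. Roytman, and G. Vorsanger. Approximating subadditive Hadamard functions on implicit matrices. arXiv preprint, 2015.

\bibitem{BLS12} J. Brody, H. Liang, and X. Sun. Space-efficient approximation scheme for circular earth mover distance. In \emph{LATIN}, 2012.

\bibitem{CKR05} G. C\u{a}linescu, H. Karloff, and Y. Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.}, 34(2), 2005.

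\bibitem{CP11} A. Chambolle and T. Pock. A first-order primal-dual algorithm for convex problems with applications to imaging. \emph{J. Math. Imaging Vision}, 40, 2011.

\bibitem{Cha02} M. Charikar. Similarity estimation techniques from rounding algorithms. In \emph{STOC}, 2002.

\bibitem{CJLW22} X. Chen, R. Jayaram, A. Levi, and E. Waingarten. New streaming algorithms for high dimensional EMD and MST. In \emph{STOC}, 2022.

\bibitem{CKMST11} P. Christiano, J. Kelner, A. M\k{a}dry, D. Spielman, and S.-H. Teng. Electrical flows, Laplacian systems, and faster approximation of maximum flow in undirected graphs. In \emph{STOC}, 2011.

\bibitem{CLPP23} V. Cohen-Addad, H. Le, M. Pilipczuk, and M. Pilipczuk. Planar and minor-free metrics embed into metrics of polylogarithmic treewidth with expected multiplicative distortion arbitrarily close to 1. In \emph{FOCS}, 2023. arXiv:2304.07268.

\bibitem{FRT04} J. Fakcharoenphol, S. Rao, and K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. System Sci.}, 69(3), 2004.

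\bibitem{GO26} C. Gartland and M. Ostrovskii. Lower estimates for $L_1$-distortion of transportation cost spaces. arXiv:2602.14852, 2026.

\bibitem{GKKRW08} D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz, and R. de Wolf. Exponential separation for one-way quantum communication complexity, with applications to cryptography. \emph{SIAM J. Comput.}, 38(5), 2008.

\bibitem{Ind04} P. Indyk. Algorithms for dynamic geometric problems over data streams. In \emph{STOC}, 2004.

\bibitem{Ind06} P. Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. \emph{J. ACM}, 53(3), 2006.

\bibitem{KNW10} D. Kane, J. Nelson, and D. Woodruff. On the exact space complexity of sketching and streaming small norms. In \emph{SODA}, 2010.

\bibitem{LN05} J. Lee and A. Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.}, 160, 2005.

\bibitem{MS13} A. McGregor and D. Stubbs. Sketching earth-mover distance on graph metrics. In \emph{APPROX}, 2013.

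\bibitem{NS07} A. Naor and G. Schechtman. Planar earthmover is not in $L_1$. \emph{SIAM J. Comput.}, 37(3), 2007.

\bibitem{New91} I. Newman. Private vs.\ common random bits in communication complexity. \emph{Inform. Process. Lett.}, 39(2), 1991.

\bibitem{NO08} H. N. Nguyen and K. Onak. Constant-time approximation algorithms via local improvements. In \emph{FOCS}, 2008.

\bibitem{SZ99} M. Saks and S. Zhou. $\mathrm{BP_HSPACE}(S)\subseteq\mathrm{DSPACE}(S^{3/2})$. \emph{J. Comput. System Sci.}, 58(2), 1999.

\bibitem{She17} J. Sherman. Generalized preconditioning and undirected minimum-cost flow. In \emph{SODA}, 2017.

\bibitem{VY11} E. Verbin and W. Yu. The streaming complexity of cycle counting, sorting by reversals, and other problems. In \emph{SODA}, 2011.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:blocks}}\label{app:blocks}

\begin{proof}
For each block $\beta$, take a random retraction $r_\beta$ of $V$ onto $\partial\beta$, and put $(R_\beta\chi)(p)=\E\,\chi(r_\beta(p))$. Any two points of $\partial\beta$ form an edge. So for every edge $e$, the slope $\nabla_eR_\beta\chi$ is a linear combination of slopes of $\chi$ on edges inside $\partial\beta$. The absolute values of its coefficients sum to at most $\alpha$.

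Given $\chi$ on $Z_\beta$, extend it to a function $\chi^\downarrow$ on $V^\beta\cup\partial\beta$ as follows. For each block $u$ of the next layer below $\beta$, set $\chi^\downarrow=R_u\chi$ on $V^u$. This is defined because $\partial u\subseteq Z_\beta$. Let $P_\beta\chi=\chi^\downarrow-R_\beta\chi$ on $V^\beta$, and $P_\beta\chi=0$ elsewhere. Note that $\chi^\downarrow-R_\beta\chi$ vanishes on $\partial\beta$, and that $P_\beta$ vanishes on constants.

For (a), fix $p\ne o$, and let $\beta_0,\dots,\beta_j$ be the blocks with $p\in V^{\beta_i}$, from the top down. Block $\beta_i$ contributes $R_{\beta_{i+1}}\varphi(p)-R_{\beta_i}\varphi(p)$ for $i<j$. The last block contributes $\varphi(p)-R_{\beta_j}\varphi(p)$. The sum telescopes, and $R_{\beta_0}\varphi=\varphi(o)$. At $p=o$ both sides of (a) are zero.

For (b), an edge outside $E^\beta$ has no end in $V^\beta$, so its slope is zero. For $e\in E^\beta$ we have $\nabla_eP_\beta\chi=\nabla_e\chi^\downarrow-\nabla_eR_\beta\chi$. The slope $\nabla_e\chi^\downarrow$ equals $\nabla_e\chi$ if $e\in E_\beta$. Otherwise $e\in E^u$ for a block $u$ of the next layer, and it equals $\nabla_eR_u\chi$. This gives (b).

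Thus the only edges $e'$ that occur for $e$ are $e$ itself, edges inside $\partial\beta$, and edges inside $\partial u$ when $e\in E^u$. The first two kinds satisfy (c). Consider the third kind. If $e\in E^v$, then $u$ and $v$ lie on a common root-to-leaf path, so $\partial u\subseteq V^v\cup\partial v$. If $e\notin E^v$, then $v$ is not an ancestor of $u$, so $\partial u$ misses $V^v$. This proves (c).

The identity in (d) is the transpose of (a), since $x$ sums to zero. For the inequality, choose a $1$-Lipschitz $\chi_\beta$ that attains $\|x_\beta\|_\ell$ for each block of one layer. The sets $E^\beta$ of a layer are disjoint. So by (b) and \eqref{eq:geo}, the function $\sum_\beta P_\beta\chi_\beta$ is $2\alpha$-Lipschitz. Pairing it with $x$ bounds the layer's contribution by $2\alpha\|x\|_\ell$.
\end{proof}

\section{Proof of Correctness of Algorithm~\ref{alg}}\label{app:alg}

Throughout this appendix, only the coins are random, and unlabeled norms of vectors in $\mathcal H$ and $\mathcal K$ are the Euclidean norms of those spaces. We have $\omega_0\le2\Lambda\|x\|$. Let $\varphi$ be a $1$-Lipschitz function on $V$ that attains $\|x\|_\ell$, and let $\chi^*=(\varphi|_{Z_\beta})_\beta\in\mathcal K$.

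\begin{lemma}\label{lem:op}
The following hold.
\begin{enumerate}
\item[(a)] $\|A_\beta\|\le1$ and $\|S\|\le D$.
\item[(b)] $A^*\xi^*=b$, $A\chi^*=\nabla\varphi$, $\ip{b}{\chi^*}=\|x\|_\ell$ and $\|\chi^*\|^2\le18\alpha^2D\omega_0$.
\item[(c)] $\|\hat b-b\|\le2^{-K}\sqrt{\omega_0}$.
\item[(d)] Every $S_v$ has squared Frobenius norm $\|S_v\|_F^2\le2^{\kappa+1}D^2\mu^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:blocks}(b) and Cauchy--Schwarz, $(\nabla_eP_\beta\chi)^2\le2\alpha\sum_{e'}|a_\beta(e,e')|(\nabla_{e'}\chi)^2$. Split $\hat w$ into $w$ and $\hat w-w$, and apply \eqref{eq:weights} to the second part. This gives
\[
\|A_\beta\chi\|^2\le\sum_{e'}c_\beta(e')(\nabla_{e'}\chi)^2+\frac{\omega(\beta)}{B^2}\max_{e'}(\nabla_{e'}\chi)^2\le Q_\beta(\chi).
\]
The blocks of a layer have disjoint sets $E^\beta$, so each layer contributes an operator of norm at most $1$ to $S$.

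(b) Since $y^*$ is a flow, $\ip{\xi^*}{A_\beta\chi}=\ip{P_\beta\chi}{x}=\ip{\chi}{x_\beta}$. The next two identities follow from Lemma~\ref{lem:blocks}(a). Finally,
\[
Q_\beta(\varphi|_{Z_\beta})\le4\alpha^2W(\beta)+2B^2\gamma\omega(\beta)+\omega(\beta)\le6\alpha^2\omega(\beta),
\]
and the weights $\omega(\beta)$ of all blocks sum to at most $3D\omega_0$.

(c) We have $\|\hat x_\beta-x_\beta\|_\ell\le2B\gamma\omega(\beta)$. A function $\chi$ on $Z_\beta$ has Lipschitz constant at most $B\sqrt{Q_\beta(\chi)/\omega(\beta)}$. Hence $\|\hat b-b\|^2\le\sum_\beta4B^4\gamma^2\omega(\beta)\le12DB^4\gamma^2\omega_0\le4^{-K}\omega_0$.

(d) Fix a child $c$ of $v$. The operator $\Pi^cA_\beta A_\beta^*(I-\Pi^c)$ is zero unless $\beta$ is a strict ancestor of $c$. We show that it then has rank at most $\mu$.

Let $g$ vanish on $E^c$, and let $\chi=A_\beta^*g$, normalized so that $\chi(o)=0$. Suppose that $\chi$ vanishes on $\partial c\cap Z_\beta$. Let $\chi'$ equal $\chi$ on $V^c\cap Z_\beta$ and $0$ elsewhere. Then $\chi'$ has the same slopes as $\chi$ on $E^c\cap E_\beta$, and zero slope on the other edges of $E_\beta$. By Lemma~\ref{lem:blocks}(c), $A_\beta\chi'$ is supported on $E^c$. Therefore
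\[
Q_\beta(\chi')=\ip{\chi}{\chi'}_{\mathcal K}=\ip{g}{A_\beta\chi'}=0 .
\]
So $\chi'=0$, and Lemma~\ref{lem:blocks}(c) gives $\Pi^cA_\beta\chi=0$. Thus the output is a linear function of the values of $\chi$ on $\partial c\cap Z_\beta$, and there are at most $\mu$ of them.

Summing over the at most $D$ blocks above $c$ gives $\|\Pi^cS(\Pi^v-\Pi^c)\|_F\le D\sqrt\mu$. The operator $\Pi_vS\Pi^v$ has rank at most $2^\kappa\mu^2$ and norm at most $D$. The summands of $S_v$ have orthogonal ranges, so (d) follows.
\end{proof}

\begin{lemma}\label{lem:var}
Let $g\in\mathcal H$ be fixed. Then $\E\|\tilde S_tg-Sg\|^2\le h^{O(1)}2^\kappa\|g\|_\infty^2\,\omega_0/R$. Moreover, $\sum_e\hat w(e)(Y_t^{\mathrm{root}}g)(e)$ is an unbiased estimate of $\sum_e\hat w(e)g(e)$, with variance at most $36L\|g\|_\infty^2\omega_0^2/R$.
\end{lemma}

\begin{proof}
Fix $v$ and one repetition $i$. For a strict descendant $a$ of $v$ with parent $a^-$, put
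\[
G_a=\frac{I_{t,i}(a|v)}{\pi(a|v)}-\frac{I_{t,i}(a^-|v)}{\pi(a^-|v)} .
\]
The error of this repetition as an estimate of $\Pi^vg$ is $\sum_aG_a\Pi^ag$. Given all other coins, $G_a$ has mean zero over $U_{t,i}(a)$. Of two distinct stations, one is not an ancestor of the other, so the $G_a$ are uncorrelated. Also $\E G_a^2\le1/\pi(a|v)\le3\omega(v)/\omega(a)$ and $\|\Pi^ag\|^2\le2\omega(a)\|g\|_\infty^2$. Hence
\[
\E\|S_vY_t^vg-S_vg\|^2\le\frac1R\sum_a6\omega(v)\|g\|_\infty^2\|S_v\Pi^a\|_F^2\le\frac{6L}{R}\,\omega(v)\|g\|_\infty^2\|S_v\|_F^2 .
\]
The last step uses that the projections $\Pi^a$ of one level have orthogonal ranges.

The errors for stations $v$ of one level have disjoint supports. Apply Cauchy--Schwarz across the $L$ levels, and use $\sum_v\omega(v)\le3L\omega_0$ and Lemma~\ref{lem:op}(d). This proves the first claim. For the second, the same expansion bounds the variance by
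\[
\frac1R\sum_a\frac{3\omega_0}{\omega(a)}\big(2\omega(a)\|g\|_\infty\big)^2\le\frac{36L\|g\|_\infty^2\omega_0^2}{R}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $r^t=b-A^*\xi^t$ and $u^t=\sigma\sum_{s=1}^tr^s$. Then $\lambda^t=A(u^t+\sigma r^t)+\delta^t$, where
\[
\delta^t=\sigma\big((t+1)A(\hat b-b)-(\tilde S_tg^t-Sg^t)\big).
\]
The vector $g^t$ depends only on the coins of earlier iterations, and $\|g^t\|_\infty\le T$. So Lemmas~\ref{lem:op} and~\ref{lem:var} give $\E\|\delta^t\|\le h^{O(1)}\big(2^{-K}+\sqrt{2^\kappa/R}\big)\sqrt{\omega_0}$, where the exponent of $h$ does not depend on $c'$. We also have $\|\xi^{t+1}-\xi^*\|\le3\sqrt{\omega_0}$ and $\omega_0\le h^{O(1)}\|x\|$. For large $c'$, Markov's inequality now shows that with probability $0.99$,
\begin{equation}\label{eq:err}
\frac1T\sum_{t<T}\big|\ip{\delta^t}{\xi^{t+1}-\xi^*}\big|\le\eps\|x\| .
\end{equation}

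Since $\xi^*\in[-1,1]^E$, the optimality condition for $\xi^{t+1}$ gives
\[
\mathcal F(\xi^{t+1})-\mathcal F(\xi^*)\le\Big\langle\frac{\xi^t-\xi^{t+1}}{\tau}+\lambda^t,\ \xi^{t+1}-\xi^*\Big\rangle .
\]
Let $G=I/\tau-\sigma S$, which is positive semidefinite by Lemma~\ref{lem:op}(a). We have the identities
\[
u^t+\sigma r^t=u^{t+1}+\sigma A^*(\xi^{t+1}-\xi^t),\qquad A^*(\xi^{t+1}-\xi^*)=-r^{t+1}.
\]
Substituting them, we find that for every $\chi\in\mathcal K$,
\begin{align*}
\mathcal F(\xi^{t+1})-\mathcal F(\xi^*)+\ip{\chi}{r^{t+1}}
&\le\ip{G(\xi^t-\xi^{t+1})}{\xi^{t+1}-\xi^*}+\frac1\sigma\ip{\chi-u^{t+1}}{u^{t+1}-u^t}\\
&\qquad+\ip{\delta^t}{\xi^{t+1}-\xi^*}\\
&\le\frac{\|\xi^t-\xi^*\|_G^2-\|\xi^{t+1}-\xi^*\|_G^2}{2}+\frac{\|\chi-u^t\|^2-\|\chi-u^{t+1}\|^2}{2\sigma}\\
&\qquad+\ip{\delta^t}{\xi^{t+1}-\xi^*}.
\end{align*}
Let $\bar{\mathcal F}$ and $\bar r$ be the averages of $\mathcal F(\xi^t)$ and $r^t$ over $1\le t\le T$. Summing over $t$ and using \eqref{eq:err} gives
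\[
\bar{\mathcal F}-\mathcal F(\xi^*)+\ip{\chi}{\bar r}\le\frac1T\Big(\frac{\|\xi^*\|^2}{2\tau}+\frac{\|\chi\|^2}{2\sigma}\Big)+\eps\|x\| .
\]
Now $\|\xi^*\|^2\le\mathcal F(\xi^*)=\|y^*\|_1\le2\|x\|$, and $\|2\chi^*\|^2\le144\sigma^2D\|x\|$ by Lemma~\ref{lem:op}(b). Since $T\ge\sigma D/\eps$, the right side is at most $74\eps\|x\|$ for both $\chi=0$ and $\chi=2\chi^*$.

Taking $\chi=0$ gives $\bar{\mathcal F}\le(1+O(\eps))\|x\|$. For $\chi=2\chi^*$, note that
\[
\ip{\chi^*}{r^t}=\|x\|_\ell-\ip{\nabla\varphi}{\xi^t}\ge\|x\|-\mathcal F(\xi^t).
\]
This gives $\bar{\mathcal F}\ge2\|x\|-\mathcal F(\xi^*)-74\eps\|x\|\ge(1-O(\eps))\|x\|$.

Finally, $\bar{\mathcal F}=\sum_e\hat w(e)\bar g(e)$, and the last line of the algorithm uses fresh coins. By Lemma~\ref{lem:var} and Chebyshev's inequality, the output is within $\eps\|x\|$ of $\bar{\mathcal F}$ with probability $0.99$.
\end{proof}

\section{Sums of Terms and Finite Precision}\label{app:sum}

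\begin{proof}[Proof of Lemma~\ref{lem:sum}]
It suffices to achieve error $O(\eta)\bar Z$ with probability $2/3$, since we can rescale $\eta$ and take a median of independent copies. Let the terms be $F_i(z_i)$, and set $F_i=0$ outside the given subset.

Draw independent uniform $u_i\in(0,1)$, and let $t_i=\lceil\min(1/u_i,100n')\rceil$. With probability $0.98$, we have $t_i\ge1/u_i$ for all $i$ and $\sum_it_i\|z_i\|_1=O(\bar Z\log n')$. Hash the indices into $O(B\eta^{-3}\log n')$ buckets, and store the sum of the vectors $t_iz_i$ in each bucket. For a fixed $i$, with probability $0.9$ the rest of its bucket has $\ell_1$ norm at most $\eta^3\bar Z/B$. Repeat the hashing $O(\log(n'B))$ times and take coordinatewise medians. With probability $0.99$ this gives vectors $\hat z_i$ such that, for all $i$,
\[
\|\hat z_i-z_i\|_1\le\eta^3\bar Z/t_i\le\eta\vartheta u_i,\qquad\text{where }\vartheta=\eta^2\bar Z .
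\]

Output $\vartheta\sum_i\#\{j\in\mathbb Z_{\ge0}:F_i(\hat z_i)\ge\vartheta(j+u_i)\}$. Since each $F_i$ is $1$-Lipschitz, the output lies between the two quantities
\[
Y_\pm=\vartheta\sum_i\#\{j\in\mathbb Z_{\ge0}:F_i(z_i)\ge(1\pm\eta)\vartheta(j+u_i)\}.
\]
The counts in $Y_\pm$ are independent. The $i$th has mean $F_i(z_i)/((1\pm\eta)\vartheta)$ and takes at most two consecutive values, so its variance is at most its mean. Hence $\E Y_\pm=\sum_iF_i(z_i)/(1\pm\eta)$ and $\mathrm{Var}\,Y_\pm\le2\vartheta\bar Z=2\eta^2\bar Z^2$. Chebyshev's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of the streaming claim in Theorem~\ref{thm:main}]
Since $x$ sums to zero, we may assume that the matrix of each map $z$ has a zero column at $o$. Its column at $p$ is then $z(\mathbf 1_p-\mathbf 1_o)$. Apply \eqref{eq:mass} and the bound on $\E W$ to these demands. With probability $0.99$, all matrix entries are at most $2^{O(h)}$ in absolute value. Otherwise the algorithm gives up.

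Round these entries to multiples of $2^{-Ch^2}$ for a large constant $C$. We have $\|x\|_1\le2\|x\|\le2W$, so the values and masses of all terms change by at most $2^{-Ch^2+O(h)}W$ in total. On the other hand, $\omega(u)\ge\gamma^L\omega_0\ge2^{-O(h^2)}W$ for every station, and $\eta_0\gamma\ge2^{-O(h)}$. So the change is at most half of the error allowed in the proof of Theorem~\ref{thm:read}. Halving $\eta$ there absorbs it.

The multipliers $\Gamma_\sch(u)$ and $t_i$ are integers of size $2^{O(h^2)}$. After scaling, each counter is therefore an integer with $O(h^2+\log U)$ bits. The same bound holds for the $\ell_1$ sketch of~\cite{KNW10}.

It remains to store the randomness, for which we use Newman's argument~\cite{New91}. The sketch is linear, so its output depends only on the final vector and the random choices. There are at most $(2U+1)^n$ final vectors. By Hoeffding's inequality and a union bound, there is a list of $O(n\log U)$ outcomes of the random choices such that, for every vector, a uniformly random outcome from the list fails with probability at most $0.01$ more than before. This list is part of the read-only tables, and the algorithm stores one index into it.
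\end{proof}

\end{document}
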